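\documentclass{article}

\newtheorem{fed}{\textbf{Definition}}[section]
\newtheorem{thm}[fed]{\textbf{Theorem}}
\newtheorem{lemma}[fed]{\textbf{Lemma}}
\newtheorem{prop}[fed]{\textbf{Proposition}}

\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{A global existence theorem for extended charges in Wheeler--Feynman electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Wheeler--Feynman equations for any number of rigid extended charges in space have a solution for all times, for arbitrary initial positions and velocities and without any smallness assumption. The proof rests on a compactness theorem for an interpolation between the Coulomb and the Wheeler--Feynman interaction.
\end{abstract}

\section{Introduction}

The attempt to formulate electrodynamics as a direct interaction between particles is more than a century old. Wheeler and Feynman \cite{wf1,wf2} based their explanation of radiation damping on such a theory, due to Schwarzschild, Tetrode and Fokker \cite{fokker}. In it no charge acts on itself, and each charge moves in half the retarded plus half the advanced field of the others. Its acceleration therefore depends on the past and on the future, with time shifts which are unbounded and depend on the unknown solution. There is no local existence theory to start from.
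\\ \\
For point charges Schild \cite{schild} found circular solutions. Two repelling point charges on a line were treated by Driver \cite{driver}, if they start at rest and far apart, and by Bauer \cite{bauer} for prescribed incoming asymptotes, see also \cite{bddh}. Deckert and Hinrichs \cite{deckert-hinrichs} solved the same equations on a half-line of times. To attack the problem in three dimensions, Bauer, Deckert and D\"urr \cite{bdd} replaced the points by $N$ smooth rigid charge distributions. For given initial positions and velocities they obtained \emph{conditional} solutions. These obey the equations on a finite time interval and are prescribed by hand outside it. The existence of solutions for all times was left open, and was expected to require good control of the asymptotic behaviour, see also the accounts in \cite{bddh,deckert-hartenstein}. We solve this problem for all $N$, all masses, all charge distributions and all initial data.
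\\ \\
The interpolation we use comes from Frauenfelder's work on frozen planet orbits in the Helium atom \cite{frauenfelder}. He joins the instantaneous interaction of the electrons by a straight line to an interaction which is nonlocal in time. The interpolated problem still has a preserved energy, whose value is not known beforehand. By combining it with a monotonicity lemma he shows that the solutions form a compact space. This allows one to carry existence from one end of the line to the other \cite{cfv}. Our argument has a similar outline, except that for us the instantaneous end is the easy one.
\\ \\
We fix $N\geq 2$, masses $m_i>0$ and charge densities $\varrho_i\in C_c^\infty(\R^3,\R)$, which need not be symmetric or have a sign. The speed of light is one. By a \emph{motion} we mean a map $q=(q_1,\ldots,q_N)\in C^1(\R,\R^{3N})$ whose velocities $v_i=\dot q_i$ satisfy
$$\beta(q):=\sup_{i,t}|v_i(t)|<1.$$
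Its momenta and its kinetic energy are
$$p_i=\frac{m_iv_i}{\sqrt{1-|v_i|^2}},\qquad K=\sum_i\frac{m_i}{\sqrt{1-|v_i|^2}}.$$
The $j$-th charge generates the potentials
\begin{equation}\label{pot}
(\phi_j,A_j)(t,x)=\frac12\sum_\pm\int_{\R^3}\frac{\varrho_j(y-q_j(s))}{|x-y|}\big(1,v_j(s)\big)\bigg|_{s=t\pm|x-y|}dy
\end{equation}
and the fields $E_j=-\nabla\phi_j-\partial_tA_j$ and $B_j=\nabla\times A_j$. The Wheeler--Feynman force on the $i$-th charge is
$$F_i(t)=\sum_{j\neq i}\int_{\R^3}\varrho_i(x-q_i(t))\big(E_j(t,x)+v_i(t)\times B_j(t,x)\big)dx.$$
The instantaneous interaction is given by the Coulomb energy
$$V(q)=\sum_{i<j}\iint\frac{\varrho_i(x-q_i)\varrho_j(y-q_j)}{|x-y|}\,dx\,dy,$$
which is smooth and bounded together with all its derivatives. For $r\in[0,1]$ we consider motions of class $C^2$ which satisfy
\begin{equation}\label{modul}
\dot p_i(t)=rF_i(t)-(1-r)\nabla_iV(q(t)),\qquad t\in\R,\quad 1\leq i\leq N.
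\end{equation}
At $r=0$ this is an ordinary differential equation. At $r=1$ it is the system of \cite{bdd}.
\\ \\
Two things could destroy compactness. First, the usual formula for the fields has denominators which degenerate at the speed of light. A very fast charge in the remote future might thus exert an arbitrarily large force today. Second, the charges might draw an unlimited amount of kinetic energy from their interaction. Conservation of energy does not obviously prevent this, since the interaction energy has no sign and is not determined by the initial data. Our first theorem excludes both.

\begin{thm}\label{bound}
There is a constant $\kappa$, depending only on the masses and the charge densities, such that all solutions $(q,r)$ of (\ref{modul}) satisfy
$$|\dot p_i(t)|\leq\kappa,\qquad K(t)\leq K(0)+\kappa\log\big(2+K(0)\big),\qquad t\in\R.$$
\end{thm}
From these bounds we obtain our main result.

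\begin{thm}\label{main}
Prescribe arbitrary positions $q_i(0)\in\R^3$ and velocities $v_i(0)$ with $|v_i(0)|<1$. The solutions $(q,r)$ of (\ref{modul}) with these data form a compact subset of $C^\infty_{\rm loc}(\R,\R^{3N})\times[0,1]$. It contains a connected set on which $r$ takes every value in $[0,1]$. In particular, the Wheeler--Feynman equations have a smooth solution for all times with the prescribed data. Its speeds are bounded away from one and its accelerations are bounded.
\end{thm}
No information on the asymptotic behaviour enters the proof, so it does not matter whether the charges scatter or form bound states. One can nevertheless prescribe the incoming asymptotes instead of the initial data. This gives a counterpart of Bauer's theorem for $N$ extended charges in space.

\begin{thm}\label{scat}
Let $u_1,\ldots,u_N$ be pairwise distinct vectors with $|u_i|<1$. There are vectors $b_1,\ldots,b_N$ such that for all $x_1,\ldots,x_N\in\R^3$ the problem (\ref{modul}) with $r=1$ has a solution satisfying
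$$q_i(t)=x_i+tu_i-b_i\log|t|+O\big(|t|^{-1/2}\big),\qquad v_i(t)=u_i+O\big(|t|^{-1}\big)$$
as $t\to-\infty$.
\end{thm}
Several ingredients of the proofs are known. The preserved energy is the version for extended charges of the one in \cite{fokker,wf2}. Conditional solutions and their limits appear in \cite{bdd,bddh}, and Leray--Schauder theory was applied on the line in \cite{bauer,deckert-hinrichs}. It is standard that derivatives of a wave tangent to the light cone decay faster than the others, and changes of variables like the one in Lemma~\ref{mon} are familiar from the Vlasov--Maxwell system, see for instance \cite{pallard}. What we add are two estimates valid for every motion. The force is bounded independently of $\beta(q)$, and the interaction energy grows at most logarithmically in $1/(1-\beta(q))$.
\\ \\
The solution in Theorem~\ref{main} is in general not unique, as we show in Appendix~\ref{osc}. Our constants are not uniform when the densities shrink to points, and we make no claim about that limit.

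\section{Proof of the main result}

The letter $c$ denotes constants which depend only on the masses and the charge densities. We first rewrite the force as an integral over time. For $i\neq j$ we set
$$\varrho_{ij}(z)=\int_{\R^3}\varrho_i(x)\varrho_j(x+z)dx,\qquad
G_{ij}(\tau,z)=\frac{|\tau|}{2}\int_{S^2}\varrho_{ij}(z+\tau\omega)d\omega.$$
The kernel $G=G_{ij}$ is continuous, even in $\tau$, and smooth on each of the closed half spaces $\pm\tau\geq0$. We write $\nabla G$ for its gradient in $z$. From $\varrho_{ji}(z)=\varrho_{ij}(-z)$ we get
\begin{equation}\label{sym}
G_{ji}(\tau,z)=G_{ij}(-\tau,-z).
\end{equation}
We choose $R\geq1$ such that all $\varrho_{ij}$ are supported in the ball of radius $R$ around the origin. For $\tau\neq0$ we abbreviate
$$h=|\tau|-|z|,\qquad n={\rm sign}(\tau)\frac{z}{|z|},$$
where for $z=0$ we replace $z/|z|$ by a fixed unit vector. Let $\chi$ be the characteristic function of the thickened light cone $\{|h|\leq R\}$.

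\begin{lemma}\label{kernel}
For $\tau\neq0$ we have
$$|G|+|\partial_\tau G|+|\nabla G|\leq\frac{c\chi}{1+|\tau|},\qquad
|\nabla G+n\,\partial_\tau G|\leq\frac{c\chi}{(1+|\tau|)^2}.$$
\end{lemma}
\textbf{Proof: } Since $G$ is even and $n$ is odd in $\tau$, we may assume $\tau>0$. Only directions $\omega$ with $|z+\tau\omega|\leq R$ contribute to $G$ and its derivatives. If there is such a direction, then $|h|\leq R$ and
\begin{equation}\label{cap}
\tau|\omega+n|\leq|\tau\omega+z|+|\tau n-z|\leq2R.
\end{equation}
Hence these directions lie in a spherical cap of area at most $c(1+\tau)^{-2}$. Let $\varrho=\varrho_{ij}$ and $\nabla\varrho$ be evaluated at $z+\tau\omega$. Then
$$\partial_\tau G=\frac12\int_{S^2}\varrho\,d\omega+\frac\tau2\int_{S^2}\omega\cdot\nabla\varrho\,d\omega,\qquad
\nabla G=\frac\tau2\int_{S^2}\nabla\varrho\,d\omega,$$
and the first estimate follows. By the divergence theorem on the sphere, the tangential gradient of a function $f$ has integral $2\int f\omega\,d\omega$. For $f(\omega)=\varrho(z+\tau\omega)$ this reads
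$$\tau\int_{S^2}\big(\nabla\varrho-(\omega\cdot\nabla\varrho)\omega\big)d\omega=2\int_{S^2}\varrho\,\omega\,d\omega.$$
Therefore
$$\nabla G+n\,\partial_\tau G=\int_{S^2}\Big(\frac\tau2(\omega\cdot\nabla\varrho)(\omega+n)+\varrho\Big(\omega+\frac n2\Big)\Big)d\omega.$$
By (\ref{cap}) the integrand is bounded, which gives the second estimate. \hfill $\square$
\\ \\
Now let $q$ be any motion and $\beta=\beta(q)$. Given $i\neq j$ and two times $t$ and $s$, we evaluate $v_i$ at $t$ and $v_j$ at $s$. We evaluate $h$, $n$, $\chi$, as well as $G$ and its derivatives, at
$$\tau=t-s,\qquad z=q_i(t)-q_j(s).$$
Suppose that $t_0$ lies in the closed interval between $s$ and $t$, and let $d_{ij}=|q_i-q_j|$. Then $|z|$ differs from $d_{ij}(t_0)$ by at most $\beta|\tau|$, so that
\begin{equation}\label{range}
\frac{d_{ij}(t_0)-R}{2}\leq|\tau|\leq\frac{d_{ij}(t_0)+R}{1-\beta}\qquad\text{whenever }\chi=1.
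\end{equation}
In particular, the time integrals involving $G$ below extend over bounded sets. Polar coordinates around $x$ in (\ref{pot}) give
$$\int_{\R^3}\varrho_i(x-x')(\phi_j,A_j)(t,x)dx=\int_\R G\big(t-s,x'-q_j(s)\big)\big(1,v_j(s)\big)ds.$$
The kernel is locally Lipschitz, so we can differentiate under the integral with respect to $t$ and $x'$. We obtain $F_i=\sum_{j\neq i}F_{ij}$ with
\begin{equation}\label{force}
F_{ij}(t)=\int_\R\Big(-\nabla G-v_j\,\partial_\tau G+v_i\times(\nabla G\times v_j)\Big)ds.
\end{equation}

\begin{lemma}\label{cont}
Let $k\geq1$. The forces of a motion of class $C^k$ are of class $C^{k-1}$. If motions $q^\nu$ with $\sup_\nu\beta(q^\nu)<1$ converge to $q$ in $C^k_{\rm loc}$, then their forces converge to those of $q$ in $C^{k-1}_{\rm loc}$.
\end{lemma}
\textbf{Proof: } We use $\tau$ as the variable of integration in (\ref{force}). For $t$ in a compact set it ranges over a fixed compact interval, by (\ref{range}) with $t_0=t$. On either side of $\tau=0$, up to the boundary, the integrand is a smooth function of $\tau$, $q_i(t)$, $v_i(t)$, $q_j(t-\tau)$ and $v_j(t-\tau)$. Both assertions follow by differentiating under the integral. \hfill $\square$
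\\ \\
A fast charge can stay in the thickened light cone for a very long time. The next lemma says that it crosses each half of the cone monotonically. It can therefore stay long only if its velocity is mostly close to $n$.

\begin{lemma}\label{mon}
For fixed $t$ the function $s\mapsto h$ is decreasing for $s<t$ and increasing for $s>t$. For every $t$, respectively every $s$, we have
$$\int_\R\chi\,(1-n\cdot v_j)\,ds\leq4R,\qquad\int_\R\chi\,(1-n\cdot v_i)\,dt\leq4R.$$
\end{lemma}
\textbf{Proof: } The function $s\mapsto h$ is Lipschitz, and where $z\neq0$ and $s\neq t$ its derivative is
$$\partial_sh={\rm sign}(s-t)(1-n\cdot v_j).$$
At almost every $s$ with $z=0$ both $v_j$ and $\partial_s|z|$ vanish, so the formula holds almost everywhere. Since $1-n\cdot v_j>0$, the monotonicity follows. On each of the two half-lines we can now use $h$ as the variable of integration, and each contributes at most the length $2R$ of $[-R,R]$. The second inequality follows in the same way from $\partial_th={\rm sign}(t-s)(1-n\cdot v_i)$. \hfill $\square$
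\\ \\
The slowly decaying part of the force vanishes when $v_j=n$. This leads to our first uniform estimate.

\begin{prop}\label{fbound}
Every motion satisfies $|F_i(t)|\leq c$ for all $t$.
\end{prop}
\textbf{Proof: } We write
\begin{eqnarray*}
\nabla G+v_j\,\partial_\tau G&=&(\nabla G+n\,\partial_\tau G)-(n-v_j)\,\partial_\tau G,\\
\nabla G\times v_j&=&(\nabla G+n\,\partial_\tau G)\times v_j+n\times(n-v_j)\,\partial_\tau G.
\end{eqnarray*}
Thus (\ref{force}) and Lemma~\ref{kernel} yield
$$|F_{ij}(t)|\leq c\int_\R\frac{ds}{(1+|\tau|)^2}+c\int_\R\frac{\chi\,|n-v_j|}{1+|\tau|}ds.$$
The first integral equals $2$. We have $|n-v_j|^2\leq2(1-n\cdot v_j)$. By the Cauchy--Schwarz inequality and Lemma~\ref{mon} the second integral is therefore at most $\sqrt{8R}\cdot\sqrt2$. \hfill $\square$
\\ \\
We turn to the interaction energy. We abbreviate
$$g_{ij}(t,s)=G_{ij}(\tau,z),\qquad k_{ij}(t,s)=(1-v_i\cdot v_j)\,\partial_\tau G_{ij}(\tau,z)$$
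and define, summing over ordered pairs,
$$U(t_0)=\sum_{i\neq j}\int_\R g_{ij}(t_0,s)ds,\qquad
W(t_0)=\sum_{i\neq j}\int_{t_0}^\infty\int_{-\infty}^{t_0}k_{ij}(t,s)\,ds\,dt.$$

\begin{prop}\label{log}
Every motion satisfies for all $t_0$
$$|U(t_0)|+|W(t_0)|\leq c\log\frac{2}{1-\beta}.$$
\end{prop}
\textbf{Proof: } We fix $i\neq j$ and put $L=d_{ij}(t_0)+R$. Let $t_0$ lie between $s$ and $t$ and let $\chi=1$. Then (\ref{range}) gives $L\leq2|\tau|+2R$, and we have
\begin{equation}\label{weight}
\frac{1}{1+|\tau|}\leq\frac{3R}{L+|\tau|},\qquad|\tau|\leq\frac{L}{1-\beta}.
\end{equation}
By Lemma~\ref{kernel} the contribution of our pair to $U(t_0)$ is hence bounded by a constant times
\begin{equation}\label{logint}
\int_0^{L/(1-\beta)}\frac{d\sigma}{L+\sigma}=\log\Big(1+\frac1{1-\beta}\Big)\leq\log\frac2{1-\beta}.
\end{equation}
Note that the distance of the charges has dropped out. For $W$ we use the inequality
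$$0\leq1-v_i\cdot v_j\leq2(1-n\cdot v_i)+2(1-n\cdot v_j).$$
Its terms are affine in each velocity, so it is enough to check it for unit vectors. For these it reads $0\leq\frac12|v_i-v_j|^2\leq|v_i-n|^2+|n-v_j|^2$. Together with Lemma~\ref{kernel} and (\ref{weight}) it shows that for $s<t_0<t$
$$|k_{ij}(t,s)|\leq c\,\frac{\chi\,(1-n\cdot v_i)}{L+t_0-s}+c\,\frac{\chi\,(1-n\cdot v_j)}{L+t-t_0}.$$
Moreover $\chi$ vanishes unless $t_0-s$ and $t-t_0$ are at most $L/(1-\beta)$. We integrate the first summand first over $t$, and the second one first over $s$. By Lemma~\ref{mon} what remains in either case is at most $4Rc$ times the integral (\ref{logint}). \hfill $\square$
\\ \\
Let $I$ be a compact interval or the whole line. We call $(q,r)$ a \emph{solution on $I$} if $q$ is a motion which is of class $C^2$ and satisfies the equations (\ref{modul}) on $I$, and whose velocities are constant on each component of $\R\setminus I$.

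\begin{lemma}\label{energy}
For a solution on $I$ the quantity
$$\mathcal{E}=K+(1-r)V+r(U+W)$$
is constant on $I$.
\end{lemma}
\textbf{Proof: } We have $\partial_tg_{ij}=\partial_\tau G+v_i\cdot\nabla G$, so (\ref{force}) implies
$$v_i\cdot F_{ij}=\int_\R\big(-v_i\cdot\nabla G-(v_i\cdot v_j)\partial_\tau G\big)ds=\int_\R\big(k_{ij}-\partial_tg_{ij}\big)ds.$$
Let $k=\sum_{i\neq j}k_{ij}$. Since $\dot K=\sum_iv_i\cdot\dot p_i$, we obtain on $I$
\begin{equation}\label{power}
\frac{d}{dt}\big(K+(1-r)V+rU\big)=r\int_\R k(t,s)ds.
\end{equation}
By (\ref{sym}) we have $k_{ji}(s,t)=-k_{ij}(t,s)$, so $k$ is antisymmetric. For $J=[t_1,t_2]$ this gives
\begin{eqnarray*}
W(t_2)-W(t_1)&=&\int_{t_2}^\infty\int_Jk\,ds\,dt-\int_J\int_{-\infty}^{t_1}k\,ds\,dt\\
&=&-\int_J\int_{\R\setminus J}k\,ds\,dt\\
&=&-\int_J\int_\R k\,ds\,dt,
\end{eqnarray*}
because the integral of $k$ over $J\times J$ vanishes. Comparison with (\ref{power}) proves the lemma. \hfill $\square$
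\\ \\
The value of $\mathcal{E}$ depends on the whole motion. But it does so only through a term which is logarithmic in the largest kinetic energy, and such a term can be absorbed.

\begin{prop}\label{kbound}
For a solution on $I$ and $t_0\in I$ we have
$$\sup_{t\in\R}K(t)\leq K(t_0)+c\log\big(2+K(t_0)\big).$$
In particular, a bound on $K(t_0)$ keeps $\beta(q)$ away from one, uniformly in $I$ and $r$.
\end{prop}
\textbf{Proof: } The supremum $K^*$ is finite since $q$ is a motion, and it equals the supremum over $I$. If $m$ is the smallest mass, then
\begin{equation}\label{betak}
\frac{2}{1-\beta}\leq\frac{4}{1-\beta^2}\leq\Big(\frac{2K^*}{m}\Big)^2.
\end{equation}
Since $V$ is bounded, Lemma~\ref{energy} and Proposition~\ref{log} imply
\begin{equation}\label{absorb}
K^*\leq K(t_0)+c\log(2+K^*).
\end{equation}
The last term is at most $\frac12K^*+c'$ for a constant $c'$ depending only on $c$. Thus $K^*\leq2K(t_0)+2c'$. Inserting this on the right of (\ref{absorb}) we get the asserted inequality. The statement on $\beta$ follows from (\ref{betak}). \hfill $\square$
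\\ \\
\textbf{Proof of Theorem~\ref{bound}: } The first bound follows from Proposition~\ref{fbound}, as $\nabla V$ is bounded. The second one is Proposition~\ref{kbound} for $I=\R$ and $t_0=0$. \hfill $\square$
\\ \\
To produce solutions we use the continuation theorem of Leray and Schauder \cite{leray-schauder}, see also \cite{browder}, in the following form. If $X$ is a Banach space and $\Phi\colon X\times[0,1]\to X$ is continuous with relatively compact image, then $\{(p,r):\Phi(p,r)=p\}$ contains a compact connected set on which $r$ takes every value in $[0,1]$.

\begin{lemma}\label{cond}
Let $I$ be compact, and prescribe positions and velocities of norm less than one at a time $t_0\in I$. The solutions on $I$ with these data contain a compact connected subset of $C^1_{\rm loc}\times[0,1]$ on which $r$ takes every value.
\end{lemma}
\textbf{Proof: } Let $X=C^0(I,\R^{3N})$. We extend $p\in X$ to $\R$ by its boundary values. The velocities $v_i=p_i/\sqrt{m_i^2+|p_i|^2}$ and the prescribed positions determine a motion $q$. It depends continuously on $p$, and $\beta(q)$ is bounded away from one on bounded subsets of $X$. With the prescribed momenta $p_i^0$ we define
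$$\Phi(p,r)_i(t)=p_i^0+\int_{t_0}^t\big(rF_i-(1-r)\nabla_iV(q)\big)dt'.$$
This map is continuous by Lemma~\ref{cont}. By Proposition~\ref{fbound} its values have a common Lipschitz constant, and they all agree at $t_0$. Hence its image is relatively compact. Its fixed points correspond to the solutions on $I$ with the given data, and the continuation theorem applies. \hfill $\square$

\begin{lemma}\label{limit}
Let $(q^\nu,r^\nu)$ be solutions on intervals containing $[-\nu,\nu]$. Suppose that their positions and kinetic energies at time zero are bounded. Then a subsequence converges in $C^1_{\rm loc}\times[0,1]$ to a solution of (\ref{modul}).
\end{lemma}
\textbf{Proof: } By Proposition~\ref{kbound} we have $\sup_\nu\beta(q^\nu)<1$, and by Proposition~\ref{fbound} the momenta have a common Lipschitz constant. The Arzel\`a--Ascoli theorem provides a convergent subsequence, and its limit is a motion. Lemma~\ref{cont} allows us to pass to the limit in the integrated form of (\ref{modul}). \hfill $\square$
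\\ \\
\textbf{Proof of Theorem~\ref{main}: } By Lemma~\ref{limit} the space of solutions with the given data is compact in $C^1_{\rm loc}\times[0,1]$. By Lemma~\ref{cont} and (\ref{modul}) a solution of class $C^k$ is of class $C^{k+1}$, and in this space convergence in $C^k_{\rm loc}$ implies convergence in $C^{k+1}_{\rm loc}$. This gives smoothness and compactness in $C^\infty_{\rm loc}$, and shows that the two topologies agree on the space of solutions.

Let $\mathcal{C}_\nu$ be the connected set of Lemma~\ref{cond} for $I=[-\nu,\nu]$ and $t_0=0$. By Propositions~\ref{fbound} and~\ref{kbound} all these sets lie in one compact metrizable subset of $C^1_{\rm loc}\times[0,1]$. A subsequence therefore converges in the Hausdorff metric to a compact set $\mathcal{C}$. As a Hausdorff limit of connected sets which project onto $[0,1]$, it is connected and projects onto $[0,1]$. By Lemma~\ref{limit} it consists of solutions of (\ref{modul}). Any of its points with $r=1$ is a global solution of the Wheeler--Feynman equations, and Theorem~\ref{bound} bounds its speeds and accelerations. \hfill $\square$

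\section{Incoming asymptotes}

In this section $r=1$, and $d(t)=\min_{i\neq j}d_{ij}(t)$. A distant charge which is strongly accelerated can exert a force of order $1/d$, and along a scattering orbit this is not integrable. We first show that this part of the force is a total derivative up to an error of order $1/d^2$.

\begin{lemma}\label{far}
For every $\beta<1$ there is a constant $C$ with the following property. If $q$ is a solution on $I$ with $\beta(q)\leq\beta$, and $d\geq5R$ on $[t_1,t_2]\subset I$, then $|\dot v_i|\leq C/d$ on this interval and
$$|v_i(t_2)-v_i(t_1)|\leq\frac{C}{d(t_1)}+\frac{C}{d(t_2)}+C\int_{t_1}^{t_2}\frac{dt}{d(t)^2}.$$
\end{lemma}
\textbf{Proof: } Let $t\in[t_1,t_2]$ and $d=d(t)$. By Lemma~\ref{mon} the set of times $s$ with $\chi=1$ has measure at most $4R/(1-\beta)$. On this set (\ref{range}) gives $|\tau|\geq2d/5$, and hence $|z|\geq d/5$. The bound on $\dot v_i$ now follows from (\ref{force}) and Lemma~\ref{kernel}. The same lemma gives
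$$\nabla G=-n\,\partial_\tau G+O(d^{-2}),\qquad\partial_tg_{ij}=(1-n\cdot v_i)\,\partial_\tau G+O(d^{-2}).$$
Expanding the double cross product, we see that the integrand in (\ref{force}) is
$$-(1-v_i\cdot v_j)\nabla G-v_j\,\partial_tg_{ij}=\xi\,\partial_tg_{ij}+O(d^{-2}),\qquad
\xi=\frac{1-v_i\cdot v_j}{1-n\cdot v_i}\,n-v_j.$$
The vector $\xi$ is bounded. Since $v_j$ is evaluated at $s$, we have $|\partial_t\xi|\leq C(|\dot v_i|+1/|z|)\leq C/d$. Together with $|g_{ij}|\leq C/d$ this shows
$$F_{ij}=\frac{d}{dt}\int_\R\xi\,g_{ij}\,ds+O(d^{-2}),\qquad\int_\R\xi\,g_{ij}\,ds=O(d^{-1}).$$
We integrate over $[t_1,t_2]$ and use that $v_i$ is a Lipschitz function of $p_i$. \hfill $\square$
\\ \\
We also need the Li\'enard--Wiechert formula, see \cite[Chapter 14]{jackson} for the retarded case, from which the advanced one follows by time reversal. The fields at $(t,x)$ of a unit point charge with world line $q_j$ are
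\begin{equation}\label{lw}
E=\frac{(1-|v_j|^2)(n-v_j)+\tau\,n\times\big((n-v_j)\times\dot v_j\big)}{\tau|\tau|\,(1-n\cdot v_j)^3},\qquad B=n\times E.
\end{equation}
Here $s$ is the retarded, respectively advanced, solution of $|t-s|=|x-q_j(s)|$. The vectors $v_j$ and $\dot v_j$ are taken at time $s$, and $\tau=t-s$, $n=(x-q_j(s))/\tau$. For a solution on $I$ the formula holds for almost all $x$. If $d(t)\geq5R$, then $F_{ij}(t)$ is obtained by evaluating the mean of the two expressions $E+v_i\times B$ at $x=q_i(t)-w$ and integrating against $\varrho_{ij}(w)dw$. Only times $s$ with $\chi=1$ occur. The integral of $\varrho_{ij}$ is $e_ie_j$, where $e_i=\int\varrho_i$.
\\ \\
\textbf{Proof of Theorem~\ref{scat}: } Place point charges $e_j$ on the world lines $tu_j$. By (\ref{lw}) the Wheeler--Feynman force on the $i$-th of them at time $t<0$ is a constant vector times $t^{-2}$. We let $b_i/t^2$ be the acceleration which this force gives to a mass $m_i$ of velocity $u_i$, and we set
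$$y_i(t)=x_i+tu_i-b_i\log|t|,\qquad\text{so that}\qquad\ddot y_i=\frac{b_i}{t^2}.$$
Let $S$ be large and $T>S$. By Lemma~\ref{cond} there is a solution $q=q^T$ on $[-T,T]$ with the same positions and velocities as $y$ at time $-T$. By Proposition~\ref{kbound} there is a $\beta<1$, independent of $S$ and $T$, which bounds $\beta(q)$ and all $|u_i|$. We put $M=6/(1-\beta)$. Let $[-T,t_*]$ be the largest interval in $[-T,-S]$ starting at $-T$ on which
\begin{equation}\label{boot}
|q_i(t)-tu_i|\leq|t|^{1/2},\qquad1\leq i\leq N.
\end{equation}
For large $S$ the inequalities are strict at $t=-T$. In what follows, constants $C$ may depend on the vectors $x_i$ and $u_i$, but not on $S$, $T$ or $t_*$.
\\ \\
\textbf{Step\,1: } For $-MT\leq t\leq t_*$ we have
\begin{equation}\label{crude}
|q_i(t)-tu_i|\leq C|t|^{1/2},\qquad|v_i(t)-u_i|+|\dot v_i(t)|\leq\frac{C}{|t|}.
\end{equation}
The $u_i$ are distinct and $S$ is large, so (\ref{boot}) implies $d(t)\geq|t|/C\geq5R$ on $[-T,t_*]$. Since $|v_i(-T)-u_i|=|b_i|/T$, the estimate on this interval follows from Lemma~\ref{far}. On $[-MT,-T)$ it holds because the motion is uniform there.
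\\ \\
\textbf{Step\,2: } For $-T\leq t\leq M^2t_*$ we have $|\ddot q_i(t)-\ddot y_i(t)|\leq C|t|^{-5/2}$.
\\ \\
First let $-T\leq t\leq Mt_*$. We claim that every $s$ with $\chi=1$ satisfies
\begin{equation}\label{window}
Mt\leq s\leq t/M,\qquad|t-s|\geq|t|/C.
\end{equation}
Indeed $d_{ij}(t)+R\leq5|t|$, so the first and the last inequality follow from (\ref{range}). At $s=t/M$ we can apply (\ref{boot}) to both charges and find
$$h\geq\Big(1-\beta-\frac2M\Big)|t|-2|t|^{1/2}>R$$
for large $S$. By Lemma~\ref{mon} the same holds for all later $s$, which proves the claim.

From (\ref{lw}), (\ref{crude}) and (\ref{window}) we get $|\dot v_i(t)|\leq C/t^2$ for $-T\leq t\leq Mt_*$. For $t<-T$ the acceleration vanishes. If now $-T\leq t\leq M^2t_*$, then by (\ref{window}) this improved bound is available at the times $s$ in (\ref{lw}). The term containing $\dot v_j$ is therefore $O(|t|^{-3})$.

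We compare the other term with its value for the world lines $tu_j$. Let $s^0$ solve $|t-s^0|=|tu_i-s^0u_j|$ and lie on the same side of $t$ as $s$. By (\ref{crude}) we have
$$|s-s^0|\leq C|t|^{1/2}+\beta|s-s^0|,$$
so that $|s-s^0|\leq C|t|^{1/2}$. Hence $n$, $\tau/t$, $v_i$ and $v_j$ differ by $O(|t|^{-1/2})$ from their values for these world lines. Since $|\tau/t|$ and $1-n\cdot v_j$ are bounded below, $\ddot q_i=b_i/t^2+O(|t|^{-5/2})$.
\\ \\
\textbf{Step\,3: } We let $T$ tend to infinity.
\\ \\
Integrating Step\,2 twice from $-T$ we obtain
\begin{equation}\label{fine}
|\dot q_i-\dot y_i|\leq C|t|^{-3/2},\qquad|q_i-y_i|\leq C|t|^{-1/2},\qquad-T\leq t\leq M^2t_*.
\end{equation}
The rest of $[-T,t_*]$ is contained in $[M^2t_*,t_*]$. There Step\,1 gives $|\dot q_i-\dot y_i|\leq C/|t|$, whose integral is at most $2C\log M$. Thus on all of $[-T,t_*]$ we have $|q_i-y_i|\leq C$ and consequently $|q_i(t)-tu_i|\leq C\log|t|$. We fix $S$ so large that this makes (\ref{boot}) strict. Then $t_*=-S$ for every $T>S$. In particular, the positions $q^T(-S)$, and with them $q^T(0)$, are bounded. By Lemma~\ref{limit} a sequence of the $q^T$ converges to a solution of (\ref{modul}). It satisfies the estimates (\ref{fine}) for all $t\leq-M^2S$, and the theorem follows. \hfill $\square$

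\appendix

\section{Two solutions with the same data}\label{osc}

This appendix is not used in the proofs above. It shows that Theorem~\ref{main} cannot be improved to a uniqueness statement. Two light identical charges which sit on top of each other can either stay at rest or oscillate together. The example is modelled on the self-oscillations of an extended charge studied by Bohm and Weinstein \cite{bohm-weinstein}.

\begin{prop}
Let $N=2$, and let $\varrho_1=\varrho_2$ be radial and not identically zero. If $m_1=m_2=m$ is small enough, then (\ref{modul}) with $r=1$ has a constant and a nonconstant periodic solution with the same positions and velocities at time zero.
\end{prop}
\textbf{Proof: } We fix a unit vector $e$ and look for solutions $q_1(t)=q_2(t)=y(\lambda t)e$ with $\lambda>0$. The kernel $G=G_{12}=G_{21}$ is radial in $z$, so the magnetic term in (\ref{force}) vanishes. Both equations reduce to $\Psi(\lambda,y)=0$, where
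$$\Psi(\lambda,y)(\theta)=\frac{m\lambda^2y''(\theta)}{(1-\lambda^2y'(\theta)^2)^{3/2}}
+\int_\R\Big(\frac1\lambda\,e\cdot\nabla G+y'(\theta-\sigma)\,\partial_\tau G\Big)d\sigma$$
and the derivatives of $G$ are taken at $\big(\sigma/\lambda,(y(\theta)-y(\theta-\sigma))e\big)$. Every constant $y$ is a solution.

Let $X^k$ be the space of even $C^k$ functions with $y(\theta+\pi)=-y(\theta)$. Since $G$ is even in both $\tau$ and $z$, and smooth on each half space, $\Psi$ is a smooth map from a neighbourhood of $(0,\infty)\times\{0\}$ in $\R\times X^2$ to $X^0$. A nonzero $y\in X^2$ is not constant and has $y'(0)=0$. It therefore has the same data as the constant $y(0)$, and it suffices to find a zero of $\Psi$ with $y\neq0$.

We abbreviate
$$\psi(\tau)=G(\tau,0)=2\pi|\tau|\varrho_{12}(\tau e),\qquad\widehat\psi(\mu)=\int_\R\psi(\tau)\cos(\mu\tau)d\tau.$$
By Kirchhoff's formula $G$ solves the wave equation for $\tau\neq0$. Hence its Hessian in $z$ at $z=0$ is $\frac13\psi''(\tau)$ times the identity. For odd $k$ and $\mu=k\lambda$ it follows that $D_y\Psi(\lambda,0)$ multiplies $\cos k\theta$ by
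\begin{eqnarray*}
&&-m\mu^2+\frac13\int_{\tau\neq0}\psi''(\tau)(1-\cos\mu\tau)d\tau+\mu\int_\R\psi'(\tau)\sin(\mu\tau)d\tau\\
&&\qquad=-\mu^2\Big(m+\frac23\widehat\psi(\mu)\Big).
\end{eqnarray*}
The right derivative of $\psi$ at zero is $a=2\pi\int\varrho_1^2>0$. Repeated integration by parts on $[0,\infty)$ gives
$$\widehat\psi(\mu)=-\frac{2a}{\mu^2}+O(\mu^{-4}),\qquad\widehat\psi\,'(\mu)=\frac{4a}{\mu^3}+O(\mu^{-5}).$$
Thus $\widehat\psi<0<\widehat\psi\,'$ on some half-line $[\mu_0,\infty)$. For $m<-\frac23\widehat\psi(\mu_0)$ the function $m+\frac23\widehat\psi$ has exactly one zero $\lambda_0$ on this half-line, and it is simple.

The operator $D_y\Psi(\lambda_0,0)\colon X^2\to X^0$ is a compact perturbation of the isomorphism $y\mapsto m\lambda_0^2y''$, so it is Fredholm of index zero. By the above its kernel is spanned by $\cos\theta$, and its image consists of the functions which are $L^2$-orthogonal to $\cos\theta$. Since the zero is simple, $\partial_\lambda D_y\Psi(\lambda_0,0)\cos\theta$ is a nonzero multiple of $\cos\theta$ and does not lie in the image. Together with $\Psi(\lambda,0)=0$ these are the hypotheses of the theorem of Crandall and Rabinowitz \cite[Theorem 1.7]{crandall-rabinowitz}. It asserts that a curve of zeros of $\Psi$ with $y\neq0$ branches off at $(\lambda_0,0)$. \hfill $\square$

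\end{document}
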